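\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\va}{\varepsilon}
\newcommand{\Sn}{\mathsf{S}}
\newcommand{\In}{\mathsf{I}}
\newcommand{\jt}{\langle t\rangle}

\begin{document}
\title[BV solutions for a heat-conductive gas]
{Global well-posedness in BV for the heat-conductive gas without viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Cauchy problem for a one-dimensional gas which conducts heat but has no viscosity. Shocks persist in this system, and each of them is a singular source for the temperature. For data that are small in $L^1\cap BV$, with temperature gradient small in $BV$, we construct a global entropy solution whose total variation decays like $t^{-1/2}$. It is unique among entropy solutions of the same regularity and of small variation, and it depends H\"older continuously on the data in $L^1$. The results hold for the ideal gas and for all genuinely nonlinear thermoelastic conductors with nonzero thermal expansion.
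\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In Lagrangian coordinates, the one-dimensional motion of an inviscid gas obeying Fourier's law is governed by
\begin{equation}\label{sys}
\left\{
\begin{aligned}
&v_t-u_x=0,\\
&u_t+p_x=0,\\
&E_t+(pu)_x=(k\theta_x)_x,\qquad E=e+\tfrac12u^2,
\end{aligned}
\right.
\end{equation}
for $x\in\R$, $t>0$. Here $v,u,\theta$ are the specific volume, the velocity and the temperature, and $k=k(v,\theta)$ is the conductivity. The pressure, the entropy and the internal energy come from a free energy $\Psi(v,\theta)$:
\begin{equation}\label{state}
p=-\Psi_v,\qquad \eta=-\Psi_\theta,\qquad e=\Psi+\theta\eta,\qquad\text{so that}\quad e_v+p=\theta p_\theta .
\end{equation}
We assume that $\Psi$ and $k$ are smooth near a state $(\bar v,\bar\theta)$, $\bar\theta>0$, at which
\begin{equation}\label{hyp}
p_v<0,\qquad p_{vv}\neq0,\qquad p_\theta\ne0,\qquad e_\theta>0,\qquad k>0 .
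\end{equation}
The main example is the ideal polytropic gas, $p=R\theta/v$, $e=C_v\theta$, $k=\kappa/v$. For general $\Psi$, \eqref{sys} is the system of nonlinear thermoelasticity. We prescribe
\begin{equation}\label{data}
(v,u,\theta)(0,x)=(v_0,u_0,\theta_0)(x)\to(\bar v,0,\bar\theta)\qquad (x\to\pm\infty),
\end{equation}
and require weak solutions to satisfy the second law of thermodynamics,
\begin{equation}\label{ent}
\eta_t\ge\Big(\frac{k\theta_x}{\theta}\Big)_x+\frac{k\theta_x^2}{\theta^2}.
\end{equation}

Smooth solutions of \eqref{sys} have been studied extensively. They are global when the data and their derivatives are small; see Slemrod \cite{Sl} and Hrusa--Tarabek \cite{HT}. For the ideal gas, Fan--Matsumura \cite{FM} proved the stability of two weak smooth shock profiles. Hou--Fan \cite{HF} treated boundary layers and rarefaction waves for the inflow problem, and Guo--Li--Wu--Xu \cite{GLWX} recently treated generic Riemann patterns. These three papers work with small $H^2$ perturbations. Some control of derivatives is needed, since Dafermos--Hsiao \cite{DH2} and Hrusa--Messaoudi \cite{HM} showed, for certain constitutive laws, that steep waves break in spite of heat conduction.

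Much less is known once shocks are present. Weak solutions have been obtained by compactness methods for special constitutive classes; see \cite{CD} for non-conductors, \cite{CMT} for a model with linear elastic part, and the book \cite{JR}. The two neighbouring systems, by contrast, are well posed for data of small variation. For $k=0$ this is the theory of Glimm \cite{Gl} and Bressan--Liu--Yang \cite{BLY}; see also \cite{Br,BD}. With viscosity it is due to Liu--Yu \cite{LY} and Wang--Yu--Zhang \cite{WYZ}. In the viscous case there are no shocks, and discontinuities stay on particle paths.

It is therefore natural to ask whether \eqref{sys} is well posed in $BV$. To our knowledge, neither a $BV$ estimate nor a uniqueness theorem has been available for general solutions with shocks, even locally in time. We prove both, globally in time, in Theorems \ref{T1} and \ref{T2}.

The obstacle is a loss of regularity. A Glimm estimate for the first two equations needs $\theta_{xx}$ to be a measure and $\theta$ to have bounded variation along the shocks. But $\theta$ solves a heat equation with discontinuous coefficients and a measure as source, and parabolic theory gives neither property for such an equation.

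Our way of overcoming this has a parallel in the work of Hou and Fan \cite{HF}. They regard \eqref{sys} as an isothermal hyperbolic system coupled to a heat equation. They control the highest boundary traces by estimating time derivatives and using the relations that the equations impose between $t$- and $x$-derivatives on the boundary \cite[Lemmas 3.4--3.6]{HF}. Here every wave front plays the part of the boundary. On a shock of speed $\lambda$,
\begin{equation}\label{idea}
[k\theta_x]=-\lambda[E]+[pu],\qquad [\theta_t]=-\lambda[\theta_x],
\end{equation}
so the jumps of $k\theta_x$ and $\theta_t$ can be subtracted. This gives an effective heat flux $G$, analogous to Hoff's effective viscous flux \cite{Ho}, and an effective time derivative $\omega$. The subtracted terms travel with the fronts and change only quadratically at interactions, as in the wave balances of \cite{BC}. Hence $\omega$ again solves a heat equation whose source is no worse than a measure, and this restores the lost regularity.

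Several tools are borrowed. Fractional steps for balance laws go back to \cite{DH1}, and front tracking for a $p$-system with a stationary parameter appears in \cite{AC}. To reach infinite time we use Dafermos' redistribution of damping \cite{Da}, which here takes the local form $v\mapsto v-c\theta$, and low frequency estimates as in \cite{LZ}. For uniqueness we use the functional of \cite{BLY} and keep its dissipation, as in \cite{GL}. The new point there is that this dissipation controls the difference of the heat sources of two solutions.

Section 2 collects the tools and states the results. Existence and decay are proved in Section 3, uniqueness and stability in Section 4.

\medskip
\noindent\emph{Notations.} A bar denotes the value at $(\bar v,\bar\theta)$, and $[g]=g^r-g^l$ is a jump in $x$. We write $A\lesssim B$ for $A\le CB$, and $\jt=2+t$. For functions of $x$, $\|g\|$ is the $L^1(\R)$ norm and $\|g\|_V=\|g\|_\infty+\TV g$. If $g(-\infty)=0$, the latter is equivalent to $\TV g$. For $0<\tau\le1$ we set
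\[
|g|_\tau=\inf\{\tau^{-1/2}\|g_1\|+\|g_2\|_V:\ g=g_1+g_2\},
\]
and $|g|_*$ is this norm for $\tau=1$. Then $|g|_\tau\le\tau^{-1/2}|g|_*$ and $|fg|_\tau\le\|f\|_V|g|_\tau$.

\section{Wave Fronts, Heat Equation and Main Results}

\subsection{Wave fronts}
Fix two constants $c,d$ and put
\[
W=(w,u,y),\qquad U=(w,u),\qquad v=\bar v+w+cy,\qquad\theta=\bar\theta+y,\qquad P=p(v,\theta)-dy .
\]
The system
\begin{equation}\label{hom}
W_t+f(W)_x=0,\qquad f(W)=(-u,P,0),
\end{equation}
is strictly hyperbolic near $W=0$. Its two \emph{acoustic} fields have speeds $\pm\sqrt{-p_v}$ and are genuinely nonlinear, and $y$ is constant along their wave curves. The remaining field has speed $0$, and $u,P$ are continuous across its contacts. The strength of a contact is $\sigma=[y]$. The strength of an acoustic wave is $\sigma=\pm[v]$, with the sign that makes rarefactions positive. Let
\begin{equation}\label{nu}
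\nu(v,\tilde v,\theta)=\Big(-\int_0^1p_v(\tilde v+s(v-\tilde v),\theta)\,ds\Big)^{1/2}.
\end{equation}
The \emph{nominal speed} of an acoustic front $x_\alpha(t)$ is $\lambda_\alpha=\pm\nu(v^l,v^r,\theta)$. For an acoustic jump satisfying the Rankine--Hugoniot conditions this is the true speed, and
\begin{equation}\label{diss}
-\lambda_\alpha[\Psi+\tfrac12u^2]+[pu]=\lambda_\alpha\Big(\int_{v^l}^{v^r}p\,dv-\frac{p^l+p^r}2[v]\Big).
\end{equation}
Since $p_{vv}\neq0$, this is negative exactly for Lax shocks.

We use the front tracking algorithm of \cite[Chapter 7]{Br}. Given $\va>0$ and a compactly supported step function of small variation, it produces a piecewise constant function with finitely many fronts and interactions, with the following properties.
\begin{itemize}
\item[(F1)] The fronts are shocks, contacts, rarefaction fronts of strength at most $\va$, and non-physical fronts. The last have a fixed large speed and total strength at most $\va$. The states of a physical front lie on a wave curve, and $\dot x_\alpha=\lambda_\alpha+O(\va)$ for acoustic fronts.
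\item[(F2)] Fronts meet in pairs. When strengths $\sigma,\sigma'$ meet, the total signed strength of each physical family and the non-physical strength change by $O(|\sigma\sigma'|)$. An outgoing wave of an incoming family is a single front. The potential $Q=\sum|\sigma_\alpha\sigma_{\alpha'}|$, summed over approaching pairs, drops by at least $|\sigma\sigma'|/2$.
\end{itemize}
Only acoustic speeds have to be perturbed to avoid triple points. So contacts are stationary, and the algorithm does not change $y$. Simultaneous events are treated one after the other.

Let $h>0$ be small, $\va=h^2$ and $t_n=nh$. An \emph{approximate solution} follows the algorithm between the times $t_n$. At $t_n$ a compactly supported step function $\Delta_n$ is added to $W$ and the algorithm is restarted; we call this an \emph{update}. We take $W$ right-continuous in $t$ and assume that $\TV W$ stays small. Interactions and updates are recorded by the measure on the time axis
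\[
\iota=\sum_{\text{interactions}}|\sigma\sigma'|\,\delta_{\text{time of interaction}}+\sum_n(\TV\Delta_n+\va)\,\delta_{t_n}.
\]

Let $l_i$ be the suitably normalized left eigenvectors of $Df(0)$. The strengths in a Riemann problem are $C^2$ functions of $(W^l,[W])$ that vanish for $[W]=0$. Hence the strengths $\sigma_i,\sigma_i'$ of the $i$-wave at a point, before and after an update, satisfy
\begin{equation}\label{upd}
\begin{aligned}
\sigma_i&=l_i\cdot[W]+O(\|W\|_\infty|[W]|),\\
\sigma_i'-\sigma_i&=l_i\cdot[\Delta_n]+O\big(\|\Delta_n\|_\infty|[W]|+(\|W\|_\infty+\|\Delta_n\|_\infty)|[\Delta_n]|\big).
\end{aligned}
\end{equation}
Non-physical fronts add errors of total size $O(\va)$. The physical part of $Q$ is a Lipschitz function of the strengths, and is unchanged when a rarefaction is divided. Therefore
\begin{equation}\label{updQ}
\sum_{x,i}|\sigma_i'-\sigma_i|\lesssim\iota(\{t_n\}),\qquad Q(t_n)-Q(t_n-)\lesssim\big(\TV W(t_n-)+\TV W(t_n)\big)\,\iota(\{t_n\}).
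\end{equation}

Motivated by \eqref{idea}, we define, for any smooth function $\Phi=\Phi(W,M)$,
\begin{equation}\label{MJ}
M(t,x)=\sum_{x_\alpha(t)<x}\big(-\lambda_\alpha[E]_\alpha+[pu]_\alpha\big),\qquad
J_\Phi(t,x)=-\sum_{x_\alpha(t)<x}\lambda_\alpha[\Phi]_\alpha .
\end{equation}
Both sums run over the acoustic fronts.

\begin{Lemma}\label{Lsum}
For $X=M$ and $X=J_\Phi$,
\[
\|X(t)\|_V\lesssim\TV W(t),\qquad \|X(t)-X(t-)\|_V\lesssim\iota(\{t\}).
\]
\end{Lemma}
\begin{proof}
Each term of $X$ has the form $\sigma g(W^l,M^l,\sigma)$, with a Lipschitz function $g$ that depends only on the family. This gives the first bound. For $X=M$ the function $g$ does not involve $M^l$. We therefore prove the second bound first for $M$ and then, by the same argument, for $J_\Phi$.

Let $\sigma,\sigma'$ interact. If the families differ, the strength $\sigma$ changes by $O(|\sigma\sigma'|)$ and the arguments of its $g$ change by $O(|\sigma'|)$. The same holds with $\sigma,\sigma'$ exchanged. If the families agree, then
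\[
(\sigma+\sigma')g(Z,\sigma+\sigma')-\sigma g(Z,\sigma)-\sigma'g(Z',\sigma')=O(|\sigma\sigma'|)
\]
for left states $Z$ and $Z'=Z+O(|\sigma|)$. New waves have total strength $O(|\sigma\sigma'|)$. So the sum of the terms at the interaction point changes by $O(|\sigma\sigma'|)$. To the right of this point $M$ is shifted by $O(|\sigma\sigma'|)$, which changes each remaining term by $O(|\sigma_\alpha\sigma\sigma'|)$.

At an update, all left states change by $O(\iota(\{t_n\}))$, and \eqref{updQ} controls the strengths. Dividing a rarefaction $\sigma_i'>0$ costs $O(\sigma_i'^2)$. This is $O(|\sigma_i'-\sigma_i|+\va\sigma_i')$ because $\sigma_i\le\va$. Summing over all points finishes the proof.
\end{proof}

We also need a sampling operator. For $g\in L^1\cap BV$, let $\Pi g=g(j\va+)$ on $[j\va,(j+1)\va)$, $j\in\mathbb Z$, cut off so far out that the discarded part has $L^1$ norm and variation at most $\va$. Then
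\begin{equation}\label{Pi}
\begin{gathered}
\TV(\Pi g-\Pi\tilde g)\le\TV(g-\tilde g)+2\va,\\
\|\Pi g-g\|\le\va(\TV g+1),\qquad\|\Pi g-g\|_\infty\le\va(\|g_x\|_\infty+1).
\end{gathered}
\end{equation}

\subsection{The heat equation}
The next estimate involves no bound on $\|a_x\|_\infty$ or $\|b_x\|_\infty$.

\begin{Lemma}\label{Lheat}
Let $0<t-s\le1$. Let $a,b$ be smooth on $[s,t]\times\R$ with bounded derivatives, and let $\Lambda^{-1}\le a,b\le\Lambda$ and $\TV a+\|a_t\|\le\Lambda$ at each time. If $\omega$ is a smooth solution of
\[
a\omega_t-(\omega_x/b)_x=g
\]
with $\|\omega\|_V$ bounded, then, with a constant depending only on $\Lambda$,
\begin{equation}\label{heat}
\|\omega(t)\|_V\lesssim|\omega(s)|_{t-s}+\int_s^t|g(t')|_{t-t'}\,dt'.
\end{equation}
\end{Lemma}
\begin{proof}
First let $a=1$, $g=0$ and $\tau=t-s$. The norm $\|\omega\|_V$ does not increase, by the maximum principle and because $\omega_x$ solves $(\omega_x)_t=(\omega_x/b)_{xx}$. By Aronson's theorem \cite{Ar}, the fundamental solution satisfies
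\[
0\le\Gamma(t',x;s,x')\le C(t'-s)^{-1/2}\exp\big(-|x-x'|^2/C(t'-s)\big),\qquad C=C(\Lambda).
\]
Apply Caccioppoli's inequality and the Cauchy--Schwarz inequality on intervals of length $\sqrt\tau$, and sum. This gives $\int_{s+\tau/2}^{t}\|\Gamma_x\|\,dt'\lesssim\sqrt\tau$. As $\|\Gamma_x\|$ does not increase, $\|\Gamma(t,\cdot\,;s,x')\|_V\lesssim\tau^{-1/2}$. Thus $\|\omega(t)\|_V\lesssim|\omega(s)|_\tau$, and Duhamel's formula gives \eqref{heat} for $a=1$.

In general use the coordinate $X=\int_0^xa\,dx'$, in which
\[
\omega_t-\big((a/b)\omega_X\big)_X=g/a-X_t\,\omega_X,\qquad|X_t|\le\Lambda .
\]
We obtain \eqref{heat} with the extra term $\int_s^t(t-t')^{-1/2}\|\omega(t')\|_Vdt'$. The singular Gronwall inequality removes it, since $|\cdot|_{t'-s'}\le\big(\frac{t-s'}{t'-s'}\big)^{1/2}|\cdot|_{t-s'}$ for $s'<t'<t$.
\end{proof}

\subsection{Main results}
We call $(v,u,\theta)$ an \emph{entropy solution} on $[0,T]$ if it satisfies \eqref{sys} and \eqref{ent} in distributions, and
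\begin{equation}\label{class}
\begin{gathered}
(v-\bar v,u,\theta-\bar\theta)\in\mathrm{Lip}([0,T];L^1),\qquad\theta_t\in L^1((0,T)\times\R),\\
\sup_{t\le T}\TV(v,u,\theta,\theta_x)(t)+\int_0^T\TV\theta_t\,dt<\infty .
\end{gathered}
\end{equation}
In this class $\theta$ is continuous and lies in $W^{1,1}_{loc}$, so test functions may be multiplied or divided by $\theta$. Hence \eqref{ent} is equivalent to $(\theta\eta)_t-\eta\theta_t\ge(k\theta_x)_x$. By the energy equation, it is then equivalent to
\begin{equation}\label{mech}
(\Psi+\tfrac12u^2)_t+(pu)_x+\eta\theta_t\le0 .
\end{equation}

Our first result is the following.

\begin{Theorem}\label{T1}
Assume \eqref{state} and \eqref{hyp}. There are $\delta_0,C>0$ such that, if
\[
N_0:=\|(v_0-\bar v,u_0,\theta_0-\bar\theta)\|+\TV(v_0,u_0,\theta_0')\le\delta_0,
\]
then \eqref{sys}, \eqref{data} has a global entropy solution. For all $t\ge0$ it satisfies
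\begin{gather*}
\|(v-\bar v,u,\theta-\bar\theta)(t)\|\le CN_0,\\
\TV(v,u,\theta,\theta_x)(t)+\int_t^{t+1}\TV\theta_t\,ds\le CN_0(1+t)^{-1/2}.
\end{gather*}
\end{Theorem}

The second result gives uniqueness and continuous dependence.

\begin{Theorem}\label{T2}
There is $\delta_1>0$ such that two entropy solutions on $[0,T]$ with the same initial data and with $\sup_t\TV(v,u,\theta)\le\delta_1$ coincide. Moreover, if $\delta_0$ is small enough, any two solutions given by Theorem \ref{T1} satisfy
\begin{equation}\label{holder}
\|(v-\tilde v,u-\tilde u,\theta-\tilde\theta)(t)\|\le C\,\|(v_0-\tilde v_0,u_0-\tilde u_0,\theta_0-\tilde\theta_0)\|^{\exp(-Ct)},\qquad t\ge0 .
\end{equation}
\end{Theorem}

\begin{Remark}
The functions $v_0,u_0,\theta_0'$ may have infinitely many jumps, and no compatibility condition or zero mass condition is imposed. By \eqref{idea}, the heat flux jumps at shocks, so $BV$ is the natural space for $\theta_x$. The constants depend on $k$, and we make no claim about the limit $k\to0$. We do not know whether \eqref{holder} holds with exponent one.
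\end{Remark}

\section{Existence and Decay}

\subsection{Reformed system}
In this section
\begin{equation}\label{const}
\gamma=\bar\theta\bar p_\theta,\qquad c=-\frac{\bar p_\theta}{2\bar p_v},\qquad d=\frac{\bar p_\theta}2,\qquad\beta=\frac{\bar\theta\bar p_\theta^{\,2}}{2\bar k}>0 .
\end{equation}
Then $P_y(0)=0$. So the acoustic covectors $l_\pm$ have no $y$-component, and across a contact $[w]=O(\|W\|_\infty|\sigma|)$. With $z=\theta-\bar\theta$, the first two equations of \eqref{sys} read
\[
W_t+f(W)_x=(-\beta U+r,\ z_t),\qquad r=\beta U-(cz_t,dz_x).
\]
The choice \eqref{const} makes $r$ free of jumps to leading order. In the scheme $y$ and $z$ are two different approximations of $\theta-\bar\theta$, and constitutive functions are evaluated at $W$.

Let $\varrho\ge0$ be smooth, of integral one and supported in $(0,1)\times(-1,1)$. Write $g^h$ for the convolution of $g(t,x)$ with $\varrho_h=h^{-2}\varrho(\cdot/h)$. It involves only times in $(t-h,t)$. Put
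\[
a=(e_\theta)^h,\qquad b=(1/k)^h,\qquad H=(M/k)^h,\qquad B=(J_{1/k})^h,\qquad J=(J_{M/k})^h .
\]

Assume $N_0>0$ and $h\le N_0$. Choose $z(0)\in C_c^\infty$ with $W^{2,1}$ norm $O(N_0)$, tending to $\theta_0-\bar\theta$ in $L^1$ as $h\to0$. Start the approximate solution at $t=-h$ from $\Pi(v_0-\bar v-cz(0),u_0,z(0))$, with $\Delta_0=0$. Once $W$ is known for $t<t_n$, solve the linear problem
\begin{equation}\label{zeq}
az_t=G_x,\qquad G:=\frac{z_x-H}{b},
\end{equation}
up to time $t_n$, and set
\begin{equation}\label{Delta}
\begin{gathered}
\Delta_n=\Big(-\beta hU(t_n-)+\Pi\int_{t_{n-1}}^{t_n}r\,dt,\ \ \Pi z(t_n)-\Pi z(t_{n-1})\Big),\\
r:=\beta U^h-(cz_t,dz_x).
\end{gathered}
\end{equation}
Thus $y=\Pi z(t_n)$ on $[t_n,t_{n+1})$. The coefficients in \eqref{zeq} are smooth, and their $x$-derivatives have compact support. So $z$ is smooth and rapidly decreasing in $x$. Finally we define
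\begin{equation}\label{omega}
\omega=z_t-BG-J .
\end{equation}
The functions $H,B,J,G,\omega$ vanish at $x=-\infty$.

Suppose that the scheme is defined for $t<T$, and put
\[
\Sn(g)=\sup_{t<T}\jt^{1/2}\|g(t)\|_V,\qquad\In(g)=\sup_{t<T}\jt^{1/2}\int_{t-1}^t\|g(s)\|_Vds ,
\]
counting only the times at which $g$ is defined. Likewise let $\In(\iota)=\sup_{t<T}\jt^{1/2}\iota((t-1,t])$. The main norm and its lower order part are
\[
N=N(T)=\sup_{t<T}\|W(t)\|+\Sn(W)+\Sn(z)+\Sn(G)+\In(\omega),\qquad L=\Sn(z)+\In(G)+\In(\omega).
\]
Note that $L\lesssim N$. We fix $T_*<\infty$ and take $T\le T_*$. The constants in terms written $O(h)$ may depend on $T_*$, and the other constants do not. For measures on $(0,T)\times\R$, $\mu\doteq\mu'$ means that
\[
\int_{(0,t]\times\R}\varphi\,d(\mu-\mu')=O(h)\|\varphi\|_{W^{1,\infty}}
\]
for all $t<T$ and all bounded Lipschitz functions $\varphi(t,x)$.

\begin{Proposition}[Consistency]\label{P1}
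If $N(T)$ is small, then
\[
v_t-u_x\doteq0,\qquad u_t+p_x\doteq0,\qquad E_t+(pu)_x\doteq(z_x/b)_x ,
\]
and $(\Psi+\frac12u^2)_t+(pu)_x+\eta z_t\doteq\mu$ for a measure $\mu\le0$.
\end{Proposition}

\begin{Proposition}[A priori estimate]\label{P2}
There are $\delta,C_0>0$, independent of $h$ and $T_*$, such that $N(T)\le\delta$ implies $N(T)\le C_0N_0+O(h)$.
\end{Proposition}

We first deduce the theorem from these propositions and from Lemma \ref{L1} below.

\begin{proof}[Proof of Theorem \ref{T1}]
Take $h$ small, depending on $T_*$ and $N_0$. Initially $N(0+)\lesssim N_0$. Suppose $N(T)\le2C_0N_0$. An interaction at time $T$ increases $\Sn(W)$ at most by a fixed factor. By \eqref{b2}, an update at time $T$ increases $N$ by at most $CN_0$. The norms of $z,G,\omega$ are continuous in $T$. So the scheme extends beyond $T$ with $N\le CN_0\le\delta$, and Proposition \ref{P2} restores $N\le2C_0N_0$. Hence $N(T_*)\le2C_0N_0$.

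Now let $T_*\to\infty$, and let $h\to0$ fast enough. By Helly's theorem and \eqref{b3}, a subsequence of $W(t)$ converges in $L^1_{loc}$ for every $t$. The limit defines $(v,u,\theta)$. It is Lipschitz in time with values in $L^1$, and it takes the initial data. By \eqref{b1} and \eqref{b3}, $z\to\theta-\bar\theta$ and $z_x\to\theta_x$ in $L^1_{loc}$. Since
\[
\iint z_t^2\,dx\,dt\le\sup_t\|z_t\|\int\|z_t\|_\infty dt,
\]
also $z_t\rightharpoonup\theta_t$ in $L^2$ on bounded time intervals. Proposition \ref{P1} now yields \eqref{sys} and \eqref{mech}. The stated bounds follow from \eqref{b1} and lower semicontinuity.
\end{proof}

\subsection{A priori estimates}
From now on $N\le\delta\le1$, with $\delta$ small. We put $\iota^h(t)=h^{-1}\iota((t-h,t])$. The symbol $\mathcal Q$ stands for any function with $\|\mathcal Q(t)\|_V\lesssim N^2\jt^{-1}+\va$.

\begin{Lemma}\label{L1}
The following bounds hold, the second line for $0<t_n\le T$:
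\begin{gather}
\Sn(z_x)+\sup_t\jt^{1/2}\|z_t\|\lesssim N,\qquad\In(z_x)+\In(z_t)\lesssim\Sn(W)+L,\label{b1}\\
\TV\Delta_n\lesssim h\TV W(t_n-)+\int_{t_{n-1}}^{t_n}\|(U^h,z_t,z_x)\|_Vdt+\va,\qquad\|\Delta_n\|\lesssim h,\label{b2}\\
\|W(t)-W(s)\|\lesssim|t-s|+h,\qquad\|y-z\|\lesssim h,\qquad\int_0^T\|y-z\|_\infty dt=O(h),\label{b3}\\
\|a_t\|+\|b_t\|\lesssim1,\qquad\In(\iota)\lesssim\Sn(W)+L+O(h).\label{b4}
\end{gather}
Moreover $b_t=B_x+\rho_1$ and $H_t=J_x+\rho_2$, where
\begin{equation}\label{b5}
\|(\rho_1,\rho_2)\|_V\lesssim\iota^h,\qquad|B_t|_*+|J_t|_*\lesssim\Sn(W)\jt^{-1/2}+\iota^h .
\end{equation}
Finally,
\begin{equation}\label{b6}
G=\bar kz_x-\gamma u^h+\mathcal Q,\qquad\omega=z_t+\frac{\gamma\bar p_v}{\bar k}w^h+\mathcal Q,\qquad r=-\Big(c\omega,\frac d{\bar k}G\Big)+\mathcal Q .
\end{equation}
\end{Lemma}
\begin{proof}
By Lemma \ref{Lsum}, $\Sn(a-\bar e_\theta,\,b-1/\bar k,\,H,B,J)\lesssim\Sn(W)$. So \eqref{b1} follows from $z_x=bG+H$ and $z_t=G_x/a=\omega+BG+J$. Then \eqref{b2} and \eqref{b3} follow from \eqref{Pi}, \eqref{Delta} and the finite speed of the fronts. The first bound in \eqref{b3} gives $\|a_t\|+\|b_t\|\lesssim1$. In $\iota((t-1,t])$, the updates are estimated by \eqref{b1} and \eqref{b2}. The interactions contribute at most twice the total decrease of $Q$, which is controlled by $Q\lesssim(\TV W)^2$ and \eqref{updQ}. This proves \eqref{b4}.

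For $\Phi=1/k$ or $M/k$, the measure $\Phi_t-(J_\Phi)_x$ has two parts. The first consists of jumps in time, of $V$-norm $O(\iota(\{t\}))$ by Lemma \ref{Lsum}. The second comes from speed errors and non-physical fronts, and has mass $O(\va)$ at each time. After mollification its $V$-norm is $O(\va/h)$, and $\va/h\le\iota^h$. Similarly, $(J_\Phi)_t$ consists of a measure on the fronts, of mass $O(\TV W)$ at each time, and of the jumps estimated in Lemma \ref{Lsum}. This proves \eqref{b5}.

On an acoustic front, up to errors $O(|\sigma|\TV W)$,
\[
[M]=(\bar e_v+\bar p)[u]=\gamma[u],\qquad[J_{M/k}]=-\frac\gamma{\bar k}\lambda_\alpha[u]=-\frac{\gamma\bar p_v}{\bar k}[w].
\]
On a contact $[M]=[J_{M/k}]=[u]=0$ and $[w]=O(|\sigma|\TV W)$. Hence $\bar kH=\gamma u^h+\mathcal Q$ and $\bar kJ=-\gamma\bar p_vw^h+\mathcal Q$. This gives the first two formulas in \eqref{b6}. The third follows from $-c\gamma\bar p_v/\bar k=d\gamma/\bar k=\beta$.
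\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
By \eqref{b3}, $\|U^h(t)-U(t_n-)\|\lesssim h$ on $[t_{n-1},t_n]$. So, up to errors of size $h^2$ in $L^1$, the increments at $t_n$ are
\begin{equation}\label{incr}
\Delta v=0,\qquad\Delta u=-d\int_{t_{n-1}}^{t_n}z_x\,dt,\qquad\Delta y=\int_{t_{n-1}}^{t_n}z_t\,dt .
\end{equation}
The fronts satisfy the jump conditions of \eqref{hom} up to a total error $O(\va)$ at each time. Hence $v_t-u_x\doteq0$ and $u_t+P_x\doteq-dz_x$. Since $p=P+dy$ and $\|y-z\|\lesssim h$, the second relation follows.

On the fronts, $E_t+(pu)_x$ equals $M_x+duy_x$, up to a mass $O(\va)$ at each time. At $t_n$, $E$ jumps by $e_v\Delta v+e_\theta\Delta y+u\Delta u+O(|\Delta_n|^2)$, and $\sum\|\Delta_n\|\|\Delta_n\|_\infty=O(h)$. Insert \eqref{incr}, and replace $e_\theta(t_n-),u(t_n-)$ by $a(t),u(t)$. This costs $Ch\int\|(z_t,z_x)\|_\infty dt=O(h)$. Thus
\[
E_t+(pu)_x\doteq M_x+az_t+du(y-z)_x .
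\]
For a.e.\ $t$, $u$ is continuous at the jumps of $y$. Integration by parts and the last bound in \eqref{b3} give $u(y-z)_x\doteq0$. Next, $M_x+az_t=(z_x/b)_x+(M-H/b)_x$, and
\[
(bM-H)(t,x)=\iint\varrho_h(s,x')\,\frac{M(t,x)-M(t-s,x-x')}{k(t-s,x-x')}\,ds\,dx' .
\]
By Lemma \ref{Lsum}, $|M-H/b|_*\lesssim h+h\iota^h$. So $(M-H/b)_x\doteq0$, which proves the energy relation.

The same computation applies to $\Psi+\frac12u^2$, with $-\eta$ in place of $e_\theta$. In place of $M_x$ one finds the terms \eqref{diss}, which are negative on shocks, and terms $O(\sigma^2)=O(\va|\sigma|)$ on rarefaction fronts.
\end{proof}

The next lemma shows that heat conduction damps the acoustic waves.

\begin{Lemma}\label{L2}
$\Sn(W)\lesssim N_0+L+N^2+O(h)$.
\end{Lemma}
\begin{proof}
Let $\Upsilon$ be the total strength of the acoustic and non-physical fronts, plus a large multiple of $Q$. By (F2), $\Upsilon$ does not increase between updates. Since $l_\pm$ have no $y$-component,
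\[
l_\pm\cdot[\Delta_n]=-\beta h\,l_\pm\cdot[W]+O\Big(\Big|\Big[\Pi\int_{t_{n-1}}^{t_n}r\,dt\Big]\Big|\Big).
\]
So \eqref{upd}, \eqref{updQ} and $Q\lesssim N\TV W$ give
\[
\Upsilon(t_n)\le(1-\beta h)\Upsilon(t_n-)+C\int_{t_{n-1}}^{t_n}\|r\|_Vdt+CN\big(\TV\Delta_n+h\TV W(t_n-)\big)+C\va .
\]
By \eqref{b6}, $\In(r)\lesssim L+N^2+O(h)$. Iterate, group the terms in unit time intervals and use \eqref{b4}. The result is $\jt^{1/2}\Upsilon(t)\lesssim N_0+L+N^2+O(h)$. Finally $\TV W\lesssim\Upsilon+\TV y$ and $\Sn(y)\lesssim\Sn(z)+O(h)$.
\end{proof}

We turn to the temperature. Let $\chi$ be a Schwartz function of integral one whose Fourier transform has compact support. For $0<\ell<1$ let $g_\ell$ be the convolution of $g$ with $\ell^{-1}\chi(x/\ell)$. Then
\begin{equation}\label{bern}
\|g-g_\ell\|\lesssim\ell\TV g,\qquad\|\partial_xg_\ell\|\lesssim\ell^{-1}\|g_\ell\| .
\end{equation}

\begin{Lemma}\label{L3}
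With constants independent of $\ell$,
\begin{align}
\Sn(G)&\lesssim N_0+\Sn(W)+L+O(h),\label{SG}\\
\In(\omega)&\lesssim N_0+\sqrt\ell\,N+\In(\omega_\ell)+O(h).\label{Iom}
\end{align}
\end{Lemma}
\begin{proof}
Let $\rho=\rho_1G+\rho_2$, so that $\|\rho\|_V\lesssim\iota^h$. Differentiating $z_x=bG+H$ in time gives
\begin{equation}\label{Geq}
bG_t-(G_x/a)_x=-(B_xG+J_x)-\rho .
\end{equation}
Here $\|B_xG+J_x\|\lesssim\Sn(W)\jt^{-1/2}$. By \eqref{b4}, Lemma \ref{Lheat} applies with $a$ and $b$ exchanged. For $t\le1$ we start from $s=0$, where $\|G\|_V\lesssim N_0$. For $t>1$ we average over $s\in[t-1,t-\frac12]$. Together with \eqref{b4}, this proves \eqref{SG}.

Since $G_x/a=z_t=\omega+BG+J$, the terms $B_xG+J_x$ cancel in \eqref{Geq}, and
\begin{equation}\label{Gt}
bG_t=\omega_x+aBz_t-\rho .
\end{equation}
Insert this in $(az_t)_t=G_{tx}$. We obtain the key equation
\begin{equation}\label{omeq}
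a\omega_t-\Big(\frac{\omega_x}b\Big)_x=g:=\Big(\frac{aBz_t-\rho}b\Big)_x-a_tz_t-a\,(B_tG+BG_t+J_t).
\end{equation}
The first two terms of $g$ have $L^1$ norm $O(\|z_t\|_V+\iota^h)$. For the others we use \eqref{b5} and \eqref{Gt}. Thus
\[
|g|_*\lesssim\|z_t\|_V+\|\omega\|_V+\Sn(W)\jt^{-1/2}+\iota^h,\qquad\jt^{1/2}\int_{t-1}^t|g|_*\,ds\lesssim N+O(h).
\]
For $t\ge\ell$, Lemma \ref{Lheat} with $s=t-\ell$ and \eqref{bern} give
\[
\|\omega(t)\|_V\lesssim\sqrt\ell\,\|\omega(t-\ell)\|_V+\|\omega_\ell(t-\ell)\|_V+\int_{t-\ell}^t(t-s)^{-1/2}|g(s)|_*\,ds .
\]
For $t<\ell$ we start from $s=0$. There $\|z_t\|+\|BG+J\|_V\lesssim N_0$, so $|\omega(0)|_t\lesssim t^{-1/2}N_0$. Integration over unit time intervals gives \eqref{Iom}.
\end{proof}

It remains to estimate the low frequencies. From here on the terms $O(h)$ may also depend on $\ell$.

\begin{Lemma}\label{L4}
For $t<T$,
\[
\|W_\ell\|+\jt^{1/2}\big(\TV W_\ell+\TV z_\ell+\|(z_t)_\ell\|+\|\omega_\ell\|_V\big)\le C_\ell(N_0+N^2)+O(h).
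\]
\end{Lemma}
\begin{proof}
The map $W\mapsto\mathbf U=(v-\bar v,u,E-\bar e)$ is a diffeomorphism near $0$. Let $\mathbf U_t=\mathcal A\mathbf U$ be the linearization of \eqref{sys}. Write $z_x/b=\bar kz_x+(1/b-\bar k)z_x$, and replace $z$ by $y$ in the first term. By Proposition \ref{P1} and \eqref{b3},
\begin{equation}\label{lin}
\mathbf U_t-\mathcal A\mathbf U=\partial_xR_1+\partial_x^2R_2,\qquad\|R_i\|\lesssim N^2\jt^{-1/2},\quad\TV R_i\lesssim N^2\jt^{-1},
\end{equation}
up to an error which is $O(h)\|\varphi\|_{W^{2,\infty}}$ on a test function $\varphi$.

The eigenvalues $\Lambda$ of the symbol of $\mathcal A$ solve
\[
\bar e_\theta\Lambda^3+\bar k\xi^2\Lambda^2+\bar e_\theta c_s^2\xi^2\Lambda-\bar k\bar p_v\xi^4=0,\qquad c_s^2=-\bar p_v+\bar\theta\bar p_\theta^{\,2}/\bar e_\theta .
\]
Since $c_s^2>-\bar p_v>0$, the Routh--Hurwitz criterion gives $\operatorname{Re}\Lambda<0$ for $\xi\ne0$. The speeds $0,\pm c_s$ are distinct. So near $\xi=0$ the eigenvalues and eigenprojections are analytic, and
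\[
\Lambda_0=\frac{\bar k\bar p_v}{\bar e_\theta c_s^2}\xi^2+O(\xi^3),\qquad\Lambda_\pm=\pm ic_s\xi-\frac{\bar k\bar\theta\bar p_\theta^{\,2}}{2\bar e_\theta^{\,2}c_s^2}\xi^2+O(\xi^3).
\]
Let $\mathcal G$ be the Green function of $\mathcal A$, and split $\widehat{\mathcal G_\ell}$ with a smooth cutoff near $\xi=0$. Apply the inequality $\|g\|^2\lesssim\|\hat g\|_{L^2}\|\hat g'\|_{L^2}$ to each of the three modes near $0$, after removing its translation. Apply it also to the remainder, which decays exponentially. This gives
\[
\|\partial_x^j\mathcal G_\ell(t)\|\le C_{\ell,j}\jt^{-j/2},\qquad j\ge0 .
\]

Now use Duhamel's formula in \eqref{lin}. By duality, the error term contributes $O(h)$. So, up to $O(h)$ and a factor $C_\ell$, the quantities $\|\mathbf U_\ell(t)\|$ and $\TV\mathbf U_\ell(t)$ are bounded respectively by
\begin{gather*}
N_0+N^2\int_0^t\langle t-s\rangle^{-\frac12}\langle s\rangle^{-\frac12}ds\lesssim N_0+N^2,\\
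\frac{N_0}{\jt^{1/2}}+N^2\int_0^{t/2}\langle t-s\rangle^{-1}\langle s\rangle^{-\frac12}ds+N^2\int_{t/2}^t\langle t-s\rangle^{-\frac12}\langle s\rangle^{-1}ds\lesssim\frac{N_0+N^2}{\jt^{1/2}} .
\end{gather*}
As $W$ is linear in $\mathbf U$ up to quadratic terms, the bounds on $W_\ell$ follow. For $-h\le t\le0$ they are immediate. The bound on $z_\ell$ follows from $\|y-z\|\lesssim h$. By \eqref{zeq} and \eqref{b6},
\[
\bar e_\theta z_t=\bar kz_{xx}-\gamma u^h_x+\mathcal Q_x+(\bar e_\theta-a)z_t ,
\]
and \eqref{bern} gives the bound on $(z_t)_\ell$. The bound on $\omega_\ell$ then follows from \eqref{b6} and \eqref{bern}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
Apply \eqref{bern} to $W$, $z_x$ and $z_t$, and note that $\TV G\lesssim\|z_t\|$. With \eqref{b1}, \eqref{Iom} and Lemma \ref{L4}, this gives
\[
\sup_t\|W\|+L\le C\sqrt\ell\,N+C_\ell(N_0+N^2)+O(h).
\]
By Lemma \ref{L2} and \eqref{SG}, the same bound holds for $N$, with $C$ still independent of $\ell$. Choose $\ell$ with $C\sqrt\ell\le\frac14$, and then $\delta$ with $C_\ell\delta\le\frac14$.
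\end{proof}

\section{Uniqueness and Stability}

\subsection{The hyperbolic part}
In this section $c=d=0$, so $W=(v-\bar v,u,\theta-\bar\theta)$. We consider entropy solutions with $\sup_t\TV W\le\delta_1$. After cutting the time interval into finitely many pieces, we may assume that
\begin{equation}\label{small}
T\le1,\qquad\int_0^T\TV\theta_t\,dt\le\delta_1 .
\end{equation}

Given such a solution, put $y_h(t)=\Pi(\theta(t_n)-\bar\theta)$ on $[t_n,t_{n+1})$. For $s\in[0,T]$, let $W_{h,s}=(U_{h,s},y_h)$ be the approximate solution that starts at time $s$ from $(\Pi U(s),y_h(s))$, with updates $\Delta_n=(0,0,y_h(t_n)-y_h(t_{n-1}))$. Glimm's functional is the total strength plus a multiple of $Q$. It decreases at interactions, and by \eqref{updQ} it grows by $O(\TV\Delta_n+\va)$ at updates. Hence, for small $h$,
\begin{equation}\label{small2}
\sup_t\TV W_{h,s}+\iota([s,T])\lesssim\delta_1 .
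\end{equation}

For two exact or approximate solutions $W,\tilde W$ we set
\[
(\phi,\psi,\zeta)=W-\tilde W,\qquad\nu=\nu(v,\tilde v,\theta),\qquad\pi=p(v,\theta)-p(\tilde v,\theta)=-\nu^2\phi .
\]
For a smooth function $g=g(W,\tilde W)$ we define the measures
\[
\mu_1(g)=(g\phi)_t-(g\psi)_x,\qquad\mu_2(g)=(g\psi)_t+(g\pi)_x .
\]

\begin{Lemma}\label{L5}
Let $W,\tilde W$ be approximate solutions of the above kind on $[s,t]$, with the same $h$ but possibly different temperatures. If $\delta_1$ is small, then
\begin{equation}\label{LYest}
\sup_{[s,t]}\|(\phi,\psi)\|+\sum_{i=1,2}|\mu_i(g)|\big((s,t)\times\R\big)\le C_g\Big(\|(\phi,\psi)(s)\|+\int_s^t\TV\zeta\,dt'+\va\Big).
\end{equation}
\end{Lemma}
\begin{proof}
Replacing $(v,u,p)$ by $(-v,-u,-p)$ if necessary, we assume $p_{vv}>0$. Then $\nu_v$ and $\nu_{\tilde v}$ are negative and bounded away from zero.

\emph{Step 1: the functional.} Let $q_\pm=\psi\mp\nu\phi$. For $i=\pm$, let $A_i(t,x)$ be the total strength of the following physical fronts:
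\begin{itemize}
\item the fronts of $W$ and $\tilde W$ of a family slower than $i$ that lie to the right of $x$, and those of a faster family that lie to the left of $x$;
\item if $q_i(t,x)\ge0$, the $i$-fronts of $W$ to the left of $x$ and those of $\tilde W$ to the right of $x$; if $q_i(t,x)<0$, the same with left and right exchanged.
\end{itemize}
Put
\[
\Omega_i=1+K\big(A_i+C_1(\iota+\tilde\iota)((t,T])\big),\qquad\mathcal L(t)=\sum_{i=\pm}\int\Omega_i|q_i|\,dx .
\]
By (F2) and \eqref{updQ} we can fix $C_1$ so that, for either sign of $q_i$, the weights do not increase at interactions or updates. We choose $K$ large below, and then $\delta_1$ with $K\delta_1$ small. Then $1\le\Omega_i\le2$ by \eqref{small2}, and $\mathcal L$ is equivalent to $\|(\phi,\psi)\|$. An update changes $q_i$ by $O(|\Delta_n||\phi|)$. So $\mathcal L$ does not increase at interactions, and $\mathcal L(t_n)\le(1+C\|\Delta_n\|_\infty)\mathcal L(t_n-)$.

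At all other times, since $\sum_\alpha[\nu\Omega_i|q_i|]_\alpha=0$,
\[
\mathcal L'=\sum_\alpha\sum_{i=\pm}\mathcal E_{i},\qquad\mathcal E_{i}=\big[\Omega_i|q_i|(i\nu-\lambda)\big]_\alpha,\qquad\lambda=\dot x_\alpha .
\]
Contacts of $W$ and $\tilde W$ at the same point count as one front, with $|\sigma|=|[y]|+|[\tilde y]|$. Other coinciding fronts are treated as successive jumps. Non-physical fronts contribute $O(\va)$ in total. On an acoustic front we replace $\lambda$ by $\pm\nu(v^l,v^r,\theta)$ if the front belongs to $W$, and by $\pm\nu(\tilde v^l,\tilde v^r,\theta)$ if it belongs to $\tilde W$. This changes $\mathcal E_i$ by $O(r_\alpha)$, where $r_\alpha=|\sigma|(\va+\|\zeta\|_\infty)$. On a contact we put $r_\alpha=|[p(\tilde v,\theta)-p(\tilde v,\tilde\theta)]|$. Then $\sum r_\alpha\lesssim\TV\zeta+\va$.

\emph{Step 2: the estimate at a front.} Define
\[
j_1=\psi+\lambda\phi,\qquad j_2=\pi-\lambda\psi,\qquad F_\pm=(\pm\nu-\lambda)q_\pm=j_2\pm\nu j_1 .
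\]
Put $\mathcal F_i=|F_i^l|+|F_i^r|$ and $\mathcal F=\mathcal F_++\mathcal F_-$. The jump conditions give $|[j_1]|+|[j_2]|\lesssim r_\alpha$, and $|j_1|+|j_2|\lesssim\mathcal F$ on both sides. Hence
\begin{equation}\label{jumpF}
|[F_i]|\lesssim|\sigma|\mathcal F+r_\alpha .
\end{equation}
We claim that at every physical front, with $C$ independent of $K$,
\begin{equation}\label{claim}
\mathcal E_i\le-\tfrac K2|\sigma|\mathcal F_i+C(|\sigma|\mathcal F+r_\alpha).
\end{equation}

Suppose first that $i\nu-\lambda$ has the same nonzero sign $\varsigma$ on both sides. Then $\mathcal E_i=\varsigma[\Omega_i|F_i|]$. If $q_i^lq_i^r\le0$, then $\mathcal F_i=|[F_i]|$. If $q_i^lq_i^r>0$ and
\begin{equation}\label{good}
[\Omega_i]=-\varsigma K|\sigma|,
\end{equation}
then $\mathcal E_i\le-\frac K2|\sigma|\mathcal F_i+2|[F_i]|$. In both situations \eqref{claim} follows from \eqref{jumpF}. By the definition of $A_i$, this covers all fronts of a family other than $i$.

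There remain the $i$-fronts. By the reflection $(x,u)\to(-x,-u)$ we may take $i=+$. Then $|q_-|\lesssim|F_-|$, and $q_+=q_--2\nu\phi$. Let $m=1$ for a front of $W$ and $m=-1$ for a front of $\tilde W$. By the symmetry and monotonicity of $\nu$,
\begin{equation}\label{signs}
\nu^l-\lambda=m\kappa_1\phi^r,\qquad\nu^r-\lambda=m\kappa_2\phi^l,\qquad C^{-1}\le\kappa_1,\kappa_2\le C .
\end{equation}
Also $\nu^l>\nu^r$ at a shock. There are three cases.

(a) If $\nu^l\ge\lambda\ge\nu^r$, then $\mathcal E_+\le-\mathcal F_+$, which implies \eqref{claim}.

(b) If $\nu^l\le\lambda\le\nu^r$, the front is a rarefaction, so $|\sigma|\le\va$. By \eqref{signs}, $|\nu-\lambda|+|\phi|\lesssim|\sigma|$ on both sides. Hence $\mathcal F_+\lesssim|\sigma|(\mathcal F_-+\va)$, and \eqref{claim} follows from $\mathcal E_+\le2\mathcal F_+$.

(c) Otherwise $\nu-\lambda$ has one sign $\varsigma$, and $\sgn\phi=m\varsigma$ on both sides. We may assume $q_+^lq_+^r>0$, and then $[\Omega_+]=m\sgn(q_+)K|\sigma|$. If $\sgn q_+=-\sgn\phi$, this is \eqref{good}. If not, then $|q_+|\le|q_-|$. Since $|\nu-\lambda|\lesssim\delta_1$, we get $K\mathcal F_+\lesssim K\delta_1\mathcal F_-\le\mathcal F_-$. Now \eqref{claim} follows from $\mathcal E_+\le\frac K2|\sigma|\mathcal F_++2|[F_+]|$.

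\emph{Step 3: conclusion.} Take $K=2C+2$. Then
\[
\mathcal L'+\sum_{\text{physical}}|\sigma|\mathcal F\lesssim\TV\zeta+\va .
\]
As $\sum\|\Delta_n\|_\infty\lesssim1$, this bounds $\sup\mathcal L$ and $\int\sum|\sigma|\mathcal F\,dt'$ by the right side of \eqref{LYest}. On a physical front, $\mu_1(g)$ and $\mu_2(g)$ have densities $-[gj_1]+O(r_\alpha)$ and $[gj_2]+O(r_\alpha)$. Both are $O(|\sigma|\mathcal F+r_\alpha)$. Non-physical fronts contribute $O(\va)$. The mass on $t=t_n$ is $O(\|(\Delta_n,\tilde\Delta_n)\|_\infty\|(\phi,\psi)\|)$. Summing gives \eqref{LYest}.
\end{proof}

To apply this to arbitrary entropy solutions, we show that they are limits of front tracking. The proof adapts the argument of Bressan and De Lellis \cite{BD}.

We use the following facts from \cite[Theorems 2.9, 8.1 and 9.2]{Br}. System \eqref{hom} generates an $L^1$-Lipschitz semigroup $\mathcal R_\tau$ on a domain containing all integrable functions of small variation. On step functions it is given, for short times, by solving the Riemann problems. Every Lipschitz curve $X$ in the domain satisfies
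\begin{equation}\label{errf}
\|X(t)-\mathcal R_{t-s}X(s)\|\lesssim\int_s^t\liminf_{\tau\to0+}\tau^{-1}\|X(t'+\tau)-\mathcal R_\tau X(t')\|\,dt' .
\end{equation}
Let $\hat\lambda$ exceed all wave speeds. For an open interval $I$, let $I_\tau$ be $I$ shortened by $\hat\lambda\tau$ at each finite end. Then $X(\tau)=\mathcal R_\tau X_0$ satisfies, as $\tau\to0+$,
\begin{equation}\label{visc}
\int_{|x-\xi|<\hat\lambda\tau}|X(\tau)-X^\sharp(\tau)|\,dx=o(\tau),\qquad\int_{I_\tau}|X(\tau)-X^\flat(\tau)|\,dx\le C\tau\TV(X_0;I)^2+o(\tau).
\end{equation}
Here $X^\sharp$ solves the Riemann problem with data $X_0(\xi\pm)$ centered at an arbitrary point $\xi$. The function $X^\flat$ solves $X_t+Df(X_0(x_I))X_x=0$ with data $X_0$, for a point $x_I\in I$.

\begin{Lemma}\label{L6}
For every entropy solution as above and every $t\le T$, $W_{h,0}(t)\to W(t)$ in $L^1$ as $h\to0$.
\end{Lemma}
\begin{proof}
\emph{Step 1.} We show that, for a.e.\ $s$, the curve $X(\tau)=(U(s+\tau),\theta(s)-\bar\theta)$ satisfies \eqref{visc} with $X_0=W(s)$.

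The function $U$ is locally $BV$ in $(t,x)$. Outside a set of zero length, every point is a point of approximate continuity or of approximate jump \cite[Section 3.7]{AFP}. Since $\theta$ is continuous and $\theta_t$ is a function, the jumps satisfy the isothermal Rankine--Hugoniot conditions. By \eqref{mech} and \eqref{diss} they are Lax shocks, again outside a set of zero length. Choose $s$ so that the line $t=s$ misses these sets and $s$ is a Lebesgue point of $\TV U$.

The blow-ups of $U$ at $(s,\xi)$ converge in $L^1_{loc}$ to a constant or a Lax shock. They are uniformly Lipschitz in time with values in $L^1$, so they converge at every time. At time zero this identifies the states as $U(s,\xi\pm)$. At time one it gives the first part of \eqref{visc}.

Apply lower semicontinuity of the variation outside $\bar I$, and to the blow-ups at the ends of $I$. We get $\liminf_{\tau\to0}\TV(X(\tau);\R\setminus I_\tau)\ge\TV(X_0;\R\setminus I)$. Consequently
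\[
\TV(X(\tau);I_\tau)+\sup_{I_\tau}|X(\tau)-X_0(x_I)|\lesssim\TV(X_0;I)+|\TV U(s+\tau)-\TV U(s)|+o(1).
\]
The measure $X_\tau+f(X)_x$ has mass $O(\TV(\theta(s+\tau)-\theta(s)))=o(1)$ at time $\tau$. So the mass of $X_\tau+Df(X_0(x_I))X_x$ on $I_\tau$ is bounded by the square of the last right side, plus $o(1)$. Duhamel's formula and the choice of $s$ give the second part of \eqref{visc}.

Cut $\R$ at finitely many points so that $X_0$ has variation at most $\epsilon$ on each remaining open interval. Comparing \eqref{visc} for $X(\tau)$ and for $\mathcal R_\tau X_0$ gives $\|X(\tau)-\mathcal R_\tau X_0\|\le C\epsilon\tau+o(\tau)$. As $\epsilon$ is arbitrary,
\begin{equation}\label{tang}
\|X(\tau)-\mathcal R_\tau W(s)\|=o(\tau).
\end{equation}

\emph{Step 2.} Apply \eqref{errf} to the Lipschitz curve $(U_{h,s}(t'),y_h(s))$. Its jumps are those of $W_{h,s}(t')$, with $y$ shifted by $Y=y_h(s)-y_h(t')$. In the integrand, an acoustic front contributes $O(|\sigma|(\|Y\|_\infty+\va))$ and a stationary jump contributes $O(|[Y]|+\|Y\|_\infty|\sigma|)$. The non-physical fronts contribute $O(\va)$. Hence
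\[
\limsup_{h\to0}\|(U_{h,s}(s+\tau),y_h(s))-\mathcal R_\tau W(s)\|\lesssim\tau\int_s^{s+\tau}\TV\theta_t\,dt'=o(\tau).
\]

\emph{Step 3.} Let $\Theta(s)=\limsup_{h\to0}\|U_{h,s}(t)-U(t)\|$, so that $\Theta(t)=0$. Lemma \ref{L5} with $\zeta=0$ gives
\[
|\Theta(s+\tau)-\Theta(s)|\lesssim\limsup_{h\to0}\|U_{h,s}(s+\tau)-U(s+\tau)\| .
\]
The right side is always $O(\tau)$. By \eqref{tang} and Step 2 it is $o(\tau)$ for a.e.\ $s$. So $\Theta$ is constant, and $\Theta(0)=0$. The convergence of $y_h$ follows from \eqref{Pi}.
\end{proof}

\subsection{The temperature}
Let $W,\tilde W$ be two entropy solutions satisfying \eqref{small}, and put
\[
D(t)=\sup_{s\le t}\|(\phi,\psi,\zeta)(s)\|,\qquad Z(t)=\int_0^t\TV\zeta\,ds .
\]
By \eqref{class} and interpolation, $\TV\zeta$ is continuous in time. So \eqref{Pi} and Lemma \ref{L6} allow us to pass to the limit in \eqref{LYest}:
\begin{equation}\label{hypfin}
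\sup_{s\le t}\|(\phi,\psi)(s)\|+\sum_{i=1,2}|\mu_i(g)|\big((0,t)\times\R\big)\le C_g\big(D(0)+Z(t)\big).
\end{equation}

\begin{Lemma}\label{L7}
There are $t_*,C>0$, depending only on the $L^1$-Lipschitz constants of the two solutions and on $\sup_t\TV(\theta_x,\tilde\theta_x)$, such that
\begin{equation}\label{osg}
D(t)\le CD(0)+C\int_0^tD\,\Big(1+\log^+\frac1D\Big)ds,\qquad t\le\min(t_*,T).
\end{equation}
\end{Lemma}
\begin{proof}
Write $E-\tilde E=A\zeta+g_1\phi+g_2\psi$, where
\[
A=\int_0^1e_\theta(\tilde v,\tilde\theta+s\zeta)\,ds,\qquad g_1=\int_0^1e_v(\tilde v+s\phi,\theta)\,ds,\qquad g_2=\frac{u+\tilde u}2 .
\]
The difference of the two energy equations is
\begin{gather*}
(A\zeta)_t-(k\zeta_x)_x=R_x-\mu_1(g_1)-\mu_2(g_2),\\
R=(k-\tilde k)\tilde\theta_x-(pu-\tilde p\tilde u)-g_1\psi+g_2\pi .
\end{gather*}
Here $\|R\|\lesssim D$ and $\TV R\lesssim1$. Let $A^\epsilon,k^\epsilon$ be mollifications of $A,k$ in $(t,x)$, after constant extension in time. Then $X=A^\epsilon\zeta$ solves
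\begin{equation}\label{Xeq}
X_t-\big(k^\epsilon(X/A^\epsilon)_x\big)_x=R^\epsilon_x+\mu^\epsilon,
\end{equation}
where
\[
R^\epsilon=R+(k-k^\epsilon)\zeta_x,\qquad\mu^\epsilon=(A^\epsilon-A)\zeta_t+(A^\epsilon-A)_t\zeta-\mu_1(g_1)-\mu_2(g_2).
\]
The functions $A,k$ are Lipschitz in time with values in $L^1$, and $\|\zeta\|_\infty\le\TV\zeta$. So \eqref{class} and \eqref{hypfin} give, as $\epsilon\to0$,
\[
\|R^\epsilon\|\lesssim D+o(1),\qquad\TV R^\epsilon\lesssim1,\qquad|\mu^\epsilon|((0,t)\times\R)\lesssim D(0)+Z(t)+o(1).
\]

Let $\mathcal P$ be the solution operator of the homogeneous equation \eqref{Xeq} over a time interval of length $\tau$. It is an $L^1$ contraction, and uniformly in $\epsilon$,
\[
\|\mathcal Pg\|_V\lesssim\tau^{-1/2}\|g\|,\qquad\|\mathcal Pg_x\|\lesssim\tau^{-1/2}\|g\| .
\]
For the first bound, note that $Y=X/A^\epsilon$ solves $A^\epsilon Y_t-(k^\epsilon Y_x)_x=-A^\epsilon_tY$, and use Lemma \ref{Lheat} and Gronwall's inequality. For the second, the primitive $Y$ of $X$ solves $Y_t/k^\epsilon-(Y_x/A^\epsilon)_x=0$, and Lemma \ref{Lheat} applies again. Using the two bounds on the two halves of the time interval, we get
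\[
\|\mathcal Pg_x\|_V\lesssim\min\big(\tau^{-1}\|g\|,\ \tau^{-1/2}\TV g\big).
\]
Moreover $\int_0^1\min(D/\tau,\tau^{-1/2})\,d\tau\le2D(1+\log^+\frac1D)$. Apply Duhamel's formula to \eqref{Xeq} and let $\epsilon\to0$. This gives
\begin{align*}
Z(t)&\lesssim\sqrt t\,\big(D(0)+Z(t)\big)+\int_0^tD\,\Big(1+\log^+\frac1D\Big)ds,\\
\|\zeta(t)\|&\lesssim D(0)+Z(t)+\sqrt t\,D(t).
\end{align*}
For $t\le t_*$ the terms with $\sqrt t$ are absorbed. Together with \eqref{hypfin}, this proves \eqref{osg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
If $D(0)=0$, Osgood's lemma and \eqref{osg} give $D=0$ on $[0,\min(t_*,T)]$. Finitely many such steps cover the given time interval, which proves uniqueness.

For small $\delta_0$, the solutions of Theorem \ref{T1} satisfy $\TV W\le\delta_1$ and $D\le1$ for all time, and \eqref{small} on every unit interval. The constants of Lemma \ref{L7} are then uniform in time. Integrating \eqref{osg} from an arbitrary initial time $s$ gives
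\[
\|(W-\tilde W)(s+\tau)\|\le C\|(W-\tilde W)(s)\|^{\exp(-C\tau)},\qquad0\le\tau\le t_* .
\]
We iterate this estimate. The accumulated constant stays bounded, because $\sum_ne^{-Cnt_*}<\infty$. This proves \eqref{holder}.
\end{proof}

\end{document}
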